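\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cs}{\mathbf{\Sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Ra}{\mathfrak{R}}
\newcommand{\Na}{\mathfrak{N}}
\newcommand{\Aa}{\mathfrak{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

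\begin{document}
\title{Haag Duality and Relative Haag Duality\\ for the $\ph^4_3$ Field in the Vacuum Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the von Neumann algebras generated by the interacting $\ph^4$ field in three space-time dimensions, in the phase of finite susceptibility, which includes the weakly coupled model. We prove Haag duality for closed double cones, and more generally for every compact subset of the time-zero plane, together with the time-slice and split properties. Relative Haag duality in the forward light cone and the absence of DHR sectors follow. The vacuum representation is not locally Fock, and the proof uses correlation inequalities in place of a one-particle space.
\end{abstract}

\section{Introduction and Motivations}

Haag duality states that a local algebra contains every operator that locality allows it to contain. It is the hypothesis under which superselection sectors can be composed and classified \cite{DHR}. For long range forces one needs a relative form of it, in which commutants and causal complements are taken inside a forward light cone $V_+$. Camassa \cite{Cam} proved this form for the free scalar and electromagnetic fields, and Buchholz and Roberts \cite{BR} based their analysis of charges on it.

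These hypotheses are intended for interacting theories, but most of the evidence for them comes from free fields, where duality reduces to a statement about subspaces of the one-particle space \cite{Ara64,Cam}. For a general Wightman field, the theorem of Bisognano and Wichmann \cite{BW} gives duality for wedges. It leaves open whether the algebra $\Ra(O')'$ of a double cone $O$ is generated by the fields near $O$, and this can fail, for instance for generalized free fields. Duality is known for the models $P(\ph)_2$ \cite{Dri} and Yukawa$_2$ \cite{Sum}, which are locally Fock. In three dimensions that route is closed, because the time-zero $\ph^4_3$ measure is singular with respect to the free one even in finite volume \cite{AL,BG}. To our knowledge, duality for bounded regions has not been established for any interacting field in more than two space-time dimensions.

We prove it here for $\ph^4_3$. Let $\Ra(\overline O)$ be the intersection of the algebras generated by the field in the neighborhoods of $\overline O$. We show that
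\[
\Ra(O')'=\Ra(\overline O)
\]
for every double cone, and that the field in any neighborhood of the closed basis of $O$ suffices to generate these operators. We also obtain duality for regions of arbitrary topology, the split property, and relative duality in $V_+$. The results apply to every Euclidean invariant limit of the lattice model with bounded susceptibility; we do not treat the critical point or the broken phase. The closure of $O$ can be omitted for all but countably many radii, and we do not know whether exceptional radii occur.

The idea of the proof is as follows. Cover the time-zero plane by two regions which overlap in a collar. Given the field in the collar, the fields on its two sides interact through a random variable $w$, which we show to be finite although the measure itself is singular. The vector $\psi=e^{-w/2}$ removes this interaction. An operator which commutes with the fields of one region also commutes with their time derivatives, and hence with a gradient that annihilates $\psi$. A Poincar\'e inequality then forces it to preserve the space of products of $\psi$ with functions of the field in the other region. It follows that the commutants of the two regions commute with each other, which is duality.

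In Section 2 we define the model and state the one hard estimate, which concerns the two-point function with an additional mass on the time-zero plane. Its proof, in App.~\ref{app:plane}, uses a skeleton inequality of Brydges, Fr\"ohlich and Sokal \cite{BFS1,BFS2}. In Section 3 we deduce the properties of the time-zero field that we need. There we adapt the method of Bauerschmidt and Dagallier \cite{BD}, which rests on an inequality of Ding, Song and Sun \cite{DSS}, in the language of stochastic localization \cite{CE}. One of these auxiliary properties is the Markov property, proved on cylinders by Barashkov and Gunaratnam \cite{BG}; another is Araki's formula for the Hamiltonian \cite{Ara60}. Section 4 contains the proof of Haag duality, Theorem \ref{thm:duality}. In Section 5 we prove the split property, Theorem \ref{thm:split}, relative duality in $V_+$, Theorem \ref{thm:relative}, and the absence of DHR sectors, Theorem \ref{thm:DHR}.

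\section{The $\ph^4_3$ Field}

\subsection{Lattice Approximation and Net of von Neumann Algebras}

We write $x=(\tau,\bx)$ for points of $\R^3$, $\cs$ for the plane $\tau=0$ and $\theta$ for the reflection in $\cs$. On the lattice $\eps\Z^3$ the symbols $\int$ and $\int_\cs$ mean $\eps^3\sum$ and $\eps^2\sum$. Kernels, functional derivatives and white noises are normalized with respect to these measures, and $|f|$ is the norm of $f\in L^2(\cs)$.

Fix $\lambda>0$ and $r\in\R$. The lattice measure is defined by the action
\[
\int\Big(\tfrac12\ph(-\Delta\ph)+\tfrac\lambda4\ph^4+\tfrac12(r+a_\eps)\ph^2\Big),
\qquad a_\eps=-3\lambda C(0)+6\lambda^2\int C^3,
\]
where $C$ is the kernel of $(1-\Delta)^{-1}$ on $\eps\Z^3$. We consider it on the torus of side $L\in2\eps\N$, $L\geq4$, and on the box $(-L/2,L/2)^3$ with zero boundary values. The standing assumptions are:
\begin{itemize}
\item[(A)] the susceptibility $\int\langle\ph_0\ph_x\rangle\,dx$ on the torus is bounded uniformly in $\eps$ and $L$;
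\item[(B)] along a sequence $\eps_n\to0$, $L_n\to\infty$ the torus measures converge to a Euclidean invariant measure $\mu$.
\end{itemize}
Condition (A) holds for $r$ above a finite critical value $r_c(\lambda)$ \cite{BFS2,BD}. At weak coupling, that is for large $r$, the limit $\eps\to0$ followed by $L\to\infty$ is Euclidean invariant \cite{FO,MS,HM,DHYZ}, so both conditions hold for the usual weakly coupled model. The recent preprint \cite{Erg} extends the Euclidean invariance up to the critical point.

The measure $\mu$ is reflection positive. By (A) and the inequalities recalled below, it is ergodic, has an integrable two-point function and satisfies $\int e^{\ph(h)}d\mu\leq e^{c\|h\|_2^2}$. It therefore defines a Wightman field on a Hilbert space $\cH$, with vacuum $\Omega$ and Hamiltonian $H$. The smeared fields are essentially self-adjoint on a common domain, and their exponentials commute at space-like separation \cite[Sec.~6.1 and Ch.~19]{GJ}.

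\begin{defn}
For an open subset $A$ of Minkowski space-time, $\Ra(A)$ is the von Neumann algebra generated by the operators $e^{i\ph(h)}$ with $h\in C_c^\infty(A)$ real. For a compact set $K$ we put $\Ra(K):=\bigcap_{A\supset K}\Ra(A)$, where $A$ is open. A prime on a set denotes the interior of its causal complement.
\end{defn}

By the Trotter formula the net is additive on open sets, and it has the Reeh--Schlieder property.

\subsection{Correlation Inequalities}

We shall add to the action of a finite lattice model a site-dependent mass $m\geq0$ and an arbitrary external field. The value $m=\infty$ is allowed, so that conditioning on some of the $\ph_x$ is included. Let $\Gamma$ be the covariance of the resulting measure, and $S^\circ$ its covariance when the external field is removed. By Griffiths' inequality $S^\circ$ decreases when $m$ increases. The FKG inequality and the inequality of \cite{DSS}, extended to $\ph^4$ in \cite[Sec.~2]{BD}, give pointwise
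\begin{equation}\label{eq:DSS}
0\leq\Gamma\leq S^\circ,\qquad
|\Cov(F,\ph_x)|\leq(\Gamma k)(x)\quad\text{if }|\delta F/\delta\ph_y|\leq k(y).
\end{equation}
In zero field we have the Gaussian inequality \cite{BFSp}, for power series $F$ with non-negative coefficients, and the tree bound \cite{BFS1} on the connected four-point function:
\begin{gather}
\langle\ph_xF\rangle\leq\int S^\circ(x,y)\langle\delta F/\delta\ph_y\rangle\,dy,\label{eq:gauss}\\
-6\lambda\int\prod_{i=1}^4S^\circ(x_i,z)\,dz\leq u_4(x_1,\dots,x_4)\leq0.\label{eq:tree}
\end{gather}

Additional masses and fields arise when the field is observed with noise. Put $Y_m=m\ph+\sqrt m\,\xi$, with $\xi$ an independent white noise, and $Y_m=\ph$ where $m=\infty$. Conditioning on $Y_m$ adds the mass $m$ and the external field $Y_m$. For an increasing family $m_u$, the following identities are standard \cite{CE,GSV}; here $Y=Y_{m_u}$, $\Ent F=\E[F\log F]-\E F\log\E F$, and $I$ is the mutual information:
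\begin{align}
-\partial_u\E\Var(F|Y)&=\E\int\dot m_u\Cov(F,\ph_x|Y)^2,\label{eq:var}\\
-\partial_u\E\Ent(F|Y)&=\tfrac12\E\int\dot m_u\Cov(F,\ph_x|Y)^2/\E[F|Y],\label{eq:ent}\\
\partial_uI(\ph;Y)&=\tfrac12\E\int\dot m_u\Var(\ph_x|Y).\label{eq:inf}
\end{align}

\begin{lem}\label{lem:resolvent}
Let $d\geq0$ be a further finite mass, and $S^d$ the covariance in zero field with mass $m+d$. Then $\Gamma\leq S^d+S^d\,d\,\Gamma$ pointwise.
\end{lem}

\begin{proof}
Let $F(\ph)$ be the average of $\E[\ph_x|Y_d]$ over the noise. Then
\[
\Gamma(x,y)=\E\Cov(\ph_x,\ph_y|Y_d)+\Cov(F,\ph_y),
\]
and $\delta F/\delta\ph_z$ is $d(z)$ times an average of $\Cov(\ph_x,\ph_z|Y_d)$. Apply (\ref{eq:DSS}) to both terms.
\end{proof}

\subsection{Two-Point Functions}

The symbol $\lesssim$ means an inequality up to a constant which does not depend on $\eps$, $L$, or the additional masses and fields. Let $S$ be the two-point function on a torus or on $\eps\Z^3$; the latter is the increasing limit of those in boxes. Then
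\begin{equation}\label{eq:basic}
\|S\|_1+\|S-C\|_\infty\lesssim1,\qquad 0\leq\widehat S(k)\lesssim(1+|k|^2)^{-1}.
\end{equation}
On the torus the first bound is the main estimate of \cite{BFS2} when $r$ is large; see also \cite[Sec.~4]{BD}. In general it follows from (A) and $S^d\leq S\leq S^d+d\,S^d*S$ with a large constant $d$, since $\|S^d\|_2\lesssim1$. The second bound combines (A) with the infrared bound \cite{FSS}. Both pass to $\eps\Z^3$: the function there is summable by (A) and Griffiths' inequality, so at fixed $\eps$ the torus functions converge to it by the Simon--Lieb inequality \cite{BFSp}.

By (\ref{eq:basic}) the integrals of $S$ over planes parallel to $\cs$ are uniformly bounded. On $\eps\Z^3$, the reflection inequalities of \cite{MMS} give $S(x)\leq S(y)$ for $|y|_1\leq|x|_\infty$, and hence $S(x)\lesssim|x|^{-3}$.

Let $S_s$, $s\in[0,\infty]$, be the two-point function when $\frac s2\int_\cs\ph^2$ is added to the action, and let $\chi_s:=\int_\cs S_s(0,\by)\,d\by$. The following estimates are proved in App.~\ref{app:plane}.

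\begin{prop}\label{pro:plane}
On $\eps\Z^3$ the following hold; (a) holds also on tori.
\begin{itemize}
\item[(a)] $\sup_x\int_\cs S_s(x,\by)\,d\by\lesssim(1+s)^{-1}$.
\item[(b)] For large $s$ there are even non-negative convolution kernels on $\cs$ such that $S_s\leq G_s+G_s'$ on $\cs\times\cs$,
\[
\|G_s\|_1\leq s^{-1}+O(s^{-2}\log s),\qquad\|G_s'\|_1\lesssim s^{-2},
\]
and $\widehat G_s(\bp)\to0$ as $|\bp|\to\infty$, uniformly in $\eps$.
\item[(c)] $\int_\cs\min(1,|\by|^2)S_s(0,\by)\,d\by\lesssim s^{-2}$ and $S_s(0,\by)\lesssim s^{-2}(|\by|^{-2}+|\by|^{-4})$.
\item[(d)] $\int_\cs S_\infty((\tau,0),(\tau,\by))\,d\by\leq\tau+O(\tau^{3/2})$ for $0<\tau\leq1/4$.
\end{itemize}
\end{prop}

The infrared bound shows that the sharp-time fields $\ph_\tau(f)$, $f\in L^2(\cs)$, exist in $L^2(\mu)$ and are continuous in $\tau$ and $f$. We write $\ph(f)$ for $\ph_0(f)$. It is convenient to approximate $\mu$ by the measures $\mu_n$ on the boxes with parameters $\eps_n,L_n$, whose expectations we denote by $\E_n$. This is justified in App.~\ref{app:box}:

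\begin{lem}\label{lem:box}
For $f_i\in C_c^\infty(\cs)$, the joint law of finitely many fields $\ph_{\tau_i}(f_i)$ under $\mu_n$, with the times rounded to the lattice, converges to their law under $\mu$.
\end{lem}

Since $\E_n\ph(f)^2\lesssim|f|^2$, the $f_i$ may also be characteristic functions of squares.

\section{Structure of the Time-Zero Field}

\subsection{Uniform Estimates on the Lattice}

We call \emph{tilt with profile $m$} a box measure modified by a term $\frac12\int_\cs m\ph^2$, with $m:\cs\to[0,\infty]$, and by any external field. In this subsection products of kernels are taken over $\cs$. Lemma \ref{lem:resolvent} with $d=(t-m)_+$ gives, for the covariance of any tilt and any $t>0$,
\begin{equation}\label{eq:res}
\Gamma\leq S_t+tS_t1_{\{m<t\}}\Gamma .
\end{equation}

\begin{lem}\label{lem:LSI}
For a tilt with profile $m\geq s$ and a function $F$ of $\ph|_\cs$,
\[
\Ent F^2\leq2c(s)\E|\nabla F|^2,\qquad\Var F\leq c(s)\E|\nabla F|^2,
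\]
where $\nabla$ is the gradient in $L^2(\{m<\infty\})$. The constant $c(s)$ depends only on $s$, is finite for $s\geq0$, and satisfies $\limsup_{s\to\infty}s\,c(s)\leq1$.
\end{lem}

\begin{proof}
This is the argument of \cite{BD,CE}. For $u\geq s$ let $e(u)=\E\Ent(F^2|Y_{u-s})$. After this conditioning the covariance on $\cs$ has norm at most $\chi_u$ in every external field, by (\ref{eq:DSS}). Hence $\ph(f)$ is sub-Gaussian with variance parameter $\chi_u|f|^2$, and the entropy inequality gives $|\Cov(F^2,\ph)|^2\leq2\chi_u\,\E F^2\,\Ent F^2$ for the conditional measure. So $-e'\leq\chi_ue$ by (\ref{eq:ent}).

At fixed $\eps$, the Hessian of the logarithm of the density of $\ph|_\cs$ is bounded above by a constant $M_\eps$: it is minus the Hessian of the action on $\cs$ plus a conditional covariance of neighboring fields, which (\ref{eq:DSS}) bounds. For large $u$ the Bakry--\'Emery criterion \cite{BGL} thus gives $e(u)\leq2(u-M_\eps)^{-1}\E|\nabla F|^2$. The first inequality follows with the constant $\liminf_{u\to\infty}u^{-1}\exp\int_s^u\chi_v\,dv$, which is estimated by Prop.~\ref{pro:plane}(a),(b). It implies the second.
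\end{proof}

\begin{lem}\label{lem:hessian}
Let $p$ be the density of $\ph|_\cs$ under $\mu_n$, and let $\bB_1,\bB_2\subset\cs$ have positive distance, with $\bB_1$ bounded. The Hilbert--Schmidt norm of $\nabla_{\bB_1}\nabla_{\bB_2}\log p$ is bounded uniformly in $n$ and in the configuration.
\end{lem}

\begin{proof}
Let $\Gamma_s$ be the covariance of the measure proportional to $p(\ph)e^{-s|\ph-\eta|^2/2}$. By Laplace's method, for $\bx\neq\by$ the mixed derivative of $\log p$ at $\eta$ equals $\lim_{s\to\infty}s^2\Gamma_s(\bx,\by)$. Now use $0\leq\Gamma_s\leq S_s$ and Prop.~\ref{pro:plane}(c).
\end{proof}

\begin{lem}\label{lem:high}
Let $\eta>0$. For every sufficiently fine square grid on $\cs$, small $\eps$ and every tilt, $\langle f,\Gamma f\rangle\leq\eta|f|^2$ whenever $f$ has zero mean on each square.
\end{lem}

\begin{proof}
Let $P=t(G_t+G_t')$ and extend $\Gamma$ by zero outside the box. By (\ref{eq:res}) the kernel $W=S_t+P\Gamma-\Gamma$ is non-negative on $\cs\times\cs$. Its integrals in the second variable are $\lesssim1$. Those in the first variable are at most $\chi_t+(\|P\|_1-1)_+\chi_0$, which tends to $0$ as $t\to\infty$. By Schur's test $\|W\|\to0$, and therefore
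\[
\langle f,\Gamma f\rangle\leq o(1)|f|^2+\chi_0\,|f|\,|tG_tf|\qquad(t\to\infty).
\]
Fix a large $t$. If the grid has mesh $a$, the Poincar\'e inequality on each square shows that the part of $f$ with momenta $|\bp|\leq N$ has norm $\lesssim Na|f|$. By Prop.~\ref{pro:plane}(b), $|tG_tf|/|f|$ is thus small if we choose first $N$ large and then $a$ small.
\end{proof}

Conditioning on the field in a closed set $\bK$ is singular at the boundary of $\bK$, so we shall approach it gradually. Fix $u_0\geq1$ and put
\[
\bK_u=\{\bx:\operatorname{dist}(\bx,\bK)<\max(u,u_0)^{-1/8}\},\qquad m^{\bK}_u=\int_0^u1_{\bK_v}\,dv .
\]
The profile $m^\bK_\infty$ is infinite on $\bK$ and vanishes outside $\bK_{u_0}$.

\begin{lem}\label{lem:graded}
For $u\geq2u_0$ there is an even convolution kernel $T_u\geq0$ on $\cs$, with $\|T_u\|_1\lesssim u^{-3/4}$ and $\|T_u\|_2\lesssim u^{-5/8}$, such that
\[
1_{\bK_u}\Gamma\leq1_{\bK_u}(S_{u/2}+T_u\Gamma)
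\]
for every tilt with profile $m\geq m^\bK_u$. In particular, if the second variable lies in any plane parallel to $\cs$, then $1_{\bK_u}\Gamma$ is dominated by a convolution kernel with integral $\lesssim u^{-3/4}$.
\end{lem}

\begin{proof}
Take $t=u/2$ in (\ref{eq:res}). Since $m\geq t$ on $\bK_{u/2}$, the distance from $\bK_u$ to $\{m<t\}$ is at least $a=(2^{1/8}-1)u^{-1/8}$. Put $T_u(\by)=tS_t(0,\by)1_{|\by|\geq a}$. Prop.~\ref{pro:plane}(c) gives $\|T_u\|_1\lesssim u^{-1}a^{-2}$ and $\|T_u\|_2\lesssim u^{-1}a^{-3}$. The last statement follows from $\Gamma\leq S$ and Prop.~\ref{pro:plane}(a).
\end{proof}

\subsection{Convergence of Conditional Expectations}

A \emph{cylinder function} is a function, bounded together with all its derivatives, of finitely many $\ph(f)$ with $f\in C_c^\infty(\cs)$. If fields at other times are allowed we call it a \emph{space-time cylinder function}. For closed $\bK\subset\cs$, let $\cF(\bK)$ be the $\sigma$-algebra generated by the $\ph(f)$ with $f\in L^2(\bK)$, and let $\bK^\delta$ be the closed $\delta$-neighborhood of $\bK$. For $s\in\N_0$ put
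\[
Q_{s,\bK}(F):=\E\Var\big(F\,\big|\,\cF(\bK),Y_s\big),\qquad Y_s(f)=s\ph(f)+\sqrt s\,\xi(f),
\]
where $\xi$ is an independent white noise on $\cs$. The corresponding quantity for $\mu_n$ is $Q^n_{s,\bK}$.

\begin{defn}
A closed set $\bK$ is \emph{regular} if $\partial\bK$ has measure zero and $Q_{s,\bK^\delta}(F)\to Q_{s,\bK}(F)$ as $\delta\to0$, for all $s\in\N_0$ and $F\in L^2(\mu)$.
\end{defn}

The sets $\emptyset$ and $\cs$ are regular. For any closed $\bK$, the set $\bK^\delta$ is regular for all but countably many $\delta$, because $Q_{s,\bK^\delta}(F)$ is monotone in $\delta$, $L^2(\mu)$ is separable, and the boundaries are disjoint. For regular $\bK$, the smooth test functions supported in its interior generate $\cF(\bK)$.

\begin{prop}\label{pro:conv}
Let $\bK$ be regular and $F$ a real space-time cylinder function. Then $Q^n_{s,\bK}(F)\to Q_{s,\bK}(F)$. Moreover, for each $\eta>0$ there is a smooth bounded function $g$ of finitely many conditioning variables which is $\eta$-close in $L^2$ to the conditional expectation of $F$, both for $\mu$ and for all $\mu_n$ with $n$ large.
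\end{prop}

\begin{proof}
Choose $g$, with smooth test functions, such that $\E(F-g)^2<Q_{s,\bK}(F)+\eta^2$. Since $\E_n(F-g)^2\to\E(F-g)^2$, we get $\limsup Q^n_{s,\bK}(F)\leq Q_{s,\bK}(F)$. The squared distance from $g$ to the lattice conditional expectation is $\E_n(F-g)^2-Q^n_{s,\bK}(F)$, so both statements will follow from the matching lower bound.

Write $Q^n[m]=\E_n\Var(F|Y_m)$. The derivative of $F$ is dominated by a finite sum $k$ of bounded compactly supported densities on planes parallel to $\cs$. Given $\delta>0$, choose $u_0$ and a union $\mathbf P$ of squares of a grid with $\bK_{u_0}\subset\mathbf P\subset\bK^\delta$. By (\ref{eq:DSS}), (\ref{eq:var}) and Lemma \ref{lem:graded},
\[
Q^n_{s,\bK}(F)\geq Q^n[s+m^\bK_\infty]\geq Q^n[s+m^\bK_u]-O(u^{-1/2})\geq Q^n[s+u1_{\mathbf P}]-O(u^{-1/2}).
\]
Fix a large $u$. Let $m$ be $s+u1_{\mathbf P}$ on a large square $\mathbf D$ adapted to the grid, and $0$ outside it. By (\ref{eq:var}) this truncation changes $Q^n$ by at most $(s+u)\int_{\cs\setminus\mathbf D}(Sk)^2$. This is uniformly small, since $S(x)\lesssim|x|^{-3}$.

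Next we reduce to finitely many variables. Let $Z=m^{-1/2}Y_m$ on $\{m>0\}$. The Hessian of minus the logarithm of its density is $1-\sqrt m\,\Gamma\sqrt m$, where $\Gamma$ is the covariance given $Z$. Let $\eta'<1/2$. By Lemma \ref{lem:high} we can refine the grid so that $\langle\sqrt mf,\Gamma\sqrt mf\rangle\leq\eta'|f|^2$ for all $f$ with zero mean on each square. In such a direction $f$, the derivative of $\E_n[F|Z]$ is $\Cov(F,\ph(\sqrt mf)|Z)$, of modulus at most $\|F\|_\infty\sqrt{\eta'}|f|$. Let $\bar Z$ be the vector of the averages of $Z$ over the squares. The Bakry--\'Emery criterion for the law of $Z$ given $\bar Z$ yields
\[
Q^n[m]\geq\E_n\Var(F|\bar Z)-2\eta'\|F\|^2_\infty .
\]
Now $\bar Z$ consists of a fixed number of time-zero fields plus a non-degenerate Gaussian noise. By Lemma \ref{lem:box}, $\E_n\Var(F|\bar Z)\to\E\Var(F|\bar Z)$, and this limit is at least $Q_{s,\bK^\delta}(F)$. All errors are arbitrarily small, so $\liminf Q^n_{s,\bK}(F)\geq Q_{s,\bK^\delta}(F)$. Let $\delta\to0$.
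\end{proof}

\subsection{Hilbert Space and Hamiltonian}

Let $\nu$ be the restriction of $\mu$ to $\cF(\cs)$ and let $\cE$ be the quadratic form of $H$. We write $\partial_gF=\langle g,\nabla F\rangle$.

\begin{lem}\label{lem:markov}
We have $\cH=L^2(\nu)$ and $\Omega=1$. Cylinder functions belong to $D(H^{1/2})$, and $\cE(F)=\frac12\E|\nabla F|^2$ for them. For $g\in C_c^\infty(\cs)$ there is $b(g)\in L^2(\nu)$ such that, for all cylinder functions,
\begin{equation}\label{eq:ibp}
\E\,\partial_gF=-\E[b(g)F].
\end{equation}
\end{lem}

\begin{proof}
Let $F$ be a real space-time cylinder function involving only times $\tau\geq0$. The lattice Markov property gives $\E_n[F\,\theta F]=\E_nF^2-Q^n_{0,\cs}(F)$. By Prop.~\ref{pro:conv}, $\E[F\,\theta F]=\|\E[F|\cF(\cs)]\|^2$. So the vector of $\cH$ defined by $F$ has the same norm as its projection on $L^2(\nu)$. Such vectors are total, whence $\cH=L^2(\nu)$.

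In the K\"all\'en--Lehmann representation, $4\pi|x|$ times the two-point function of $\mu$ is $\int e^{-\kappa|x|}d\rho(\kappa)$. By (\ref{eq:basic}) this equals $1+O(|x|)$, so $\int d\rho=1$ and $\int\kappa\,d\rho<\infty$. Hence $\cE(\ph(f))=\frac12|f|^2$, and $\ph(f)\in D(H)$ for $f\in C_c^\infty(\cs)$.

Put $X_\tau(f)=(\ph_\tau(f)-\ph_{-\tau}(f))/\sqrt{2\tau}$; then $\E X_\tau(f)^2\to|f|^2$ as $\tau\to0$. On the lattice, given $\ph|_\cs$, the two fields are independent and equally distributed. Their variances are bounded in every external field by (\ref{eq:DSS}) and Prop.~\ref{pro:plane}(d). Therefore
\[
\E\big[e^{aX_\tau(f)}\,\big|\,\cF(\cs)\big]\leq\exp\big(\tfrac12a^2|f|^2(1+O(\sqrt\tau))\big),\qquad a\in\R,
\]
first on the lattice and then, by testing with positive cylinder functions, for $\mu$. So $\E X_\tau(f)^4$ is bounded, and the conditional second moment is at most $|f|^2(1+o(1))$. As its mean tends to $|f|^2$, it tends to $|f|^2$ in $L^1$. Polarization and Taylor's formula now give
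\[
\cE(F)=\lim_{\tau\to0}\frac1{4\tau}\E|F(\ph_\tau)-F(\ph_{-\tau})|^2=\tfrac12\E|\nabla F|^2 .
\]
In the same way $\cE(\ph(g),F)=\frac12\E\,\partial_gF$, which is (\ref{eq:ibp}) with $b(g)=-2H\ph(g)\Omega$.
\end{proof}

For open $\bB\subset\cs$ the partial gradient $\nabla_\bB=1_\bB\nabla$ is closable on cylinder functions, by (\ref{eq:ibp}). Let $\cD_\bB$ be the domain of its closure. Formula (\ref{eq:ibp}) extends to $F\in\cD_\bB$ when $g$ is supported in $\bB$.

\begin{lem}\label{lem:criterion}
Let $\bK$ be regular, $\bB=\cs\setminus\bK$ and $F\in L^2(\nu)$. If $a:=\liminf_{s\to\infty}s\,Q_{s,\bK}(F)$ is finite, then $F\in\cD_\bB$ and $\E|\nabla_\bB F|^2\leq a$.
\end{lem}

\begin{proof}
We may take $F$ real. For a finite-dimensional space $V\subset C_c^\infty(\bB)$, let $Y^V_s$ be the restriction of $Y_s$ to $V$ and $g_s=\E[F|\cF(\bK),Y_s^V]$. Given $a'>a$, we can find an arbitrarily large $s_0$ and a space $V$ with $\E(F-g_{s_0})^2<a'/s_0$. The gradient $\nabla_Yg_s$ is the conditional covariance of $F$ and $\ph|_V$. By (\ref{eq:var}), $\int_{s_0}^\infty\E|\nabla_Yg_s|^2ds<a'/s_0$, so $s^2\E|\nabla_Yg_s|^2\leq a'$ for some $s\geq s_0$.

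Let $F_s=\E_\xi g_s$ be the average over the noise. Then $\|F-F_s\|^2\leq a'/s_0$. For a smooth bounded function $g$ of $Y^V_s$ and finitely many fields in the interior of $\bK$, we have
\[
\nabla_\bB\E_\xi g=s\,\E_\xi\nabla_Yg=\sqrt s\,\E_\xi[g\,\xi|_V].
\]
The last expression is continuous in the $L^2$ norm of $g$. Hence $F_s\in\cD_\bB$ and $\E|\nabla_\bB F_s|^2\leq a'$. Let $s_0\to\infty$ and use that $\nabla_\bB$ is closed.
\end{proof}

For functions $F_n$ of the lattice time-zero field with $\sup_n\E_n|F_n|^2<\infty$, we write $F_n\rightharpoonup F\in L^2(\nu)$ if $\E_n[F_n\Phi]\to\E[F\Phi]$ for all cylinder functions $\Phi$. Every such bounded sequence has a subsequence which converges in this sense. The next proposition collects what is needed below.

\begin{prop}\label{pro:structure}
Let $\bK$ be regular and $\bB=\cs\setminus\bK$.
\begin{enumerate}
\item $D(H^{1/2})=\cD_\cs$, and $\cE(F)=\frac12\E|\nabla F|^2$ on this domain.
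\item $\E\Var(F|\cF(\bK))\leq c(0)\E|\nabla_\bB F|^2$ for $F\in\cD_\bB$. In particular the vacuum is unique and $H$ has a gap.
\item If $F_n\rightharpoonup F$ and $\sup_n\E_n|\nabla_\bB F_n|^2<\infty$, then $F\in\cD_\bB$, and $\partial_gF_n\rightharpoonup\partial_gF$ for $g\in C_c^\infty(\bB)$.
\item For real $f\in C_c^\infty(\cs)$, $e^{i\ph(f)}\in\Ra(A)$ for every open $A\supset\operatorname{supp}f$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $F$ be a real cylinder function and $F_\tau$ its Euclidean time translate. Then
\[
Q_{s,\emptyset}(e^{-\tau H}F)=Q_{s,\emptyset}(F_\tau)-Q_{0,\cs}(F_\tau).
\]
On the lattice the right hand side is $\lesssim\int_s^\infty u^{-2}du$, by (\ref{eq:var}) and Prop.~\ref{pro:plane}(a). This passes to the limit by Prop.~\ref{pro:conv}, so $e^{-\tau H}F\in\cD_\cs$ by Lemma \ref{lem:criterion}. These vectors span a dense subspace of $D(H^{1/2})$, in which $\cD_\cs$ is closed by Lemma \ref{lem:markov}.

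2. For cylinder functions this is the limit of Lemma \ref{lem:LSI}, and it extends by closure. For the gap take $\bK=\emptyset$.

3. The argument is that of Mosco convergence \cite{KS}. By the second part of Prop.~\ref{pro:conv}, the polarized forms satisfy $Q^n_{s,\bK}(F_n,\Phi)\to Q_{s,\bK}(F,\Phi)$ for cylinder functions $\Phi$. Expanding $Q^n_{s,\bK}(F_n-\Phi)\geq0$ and letting $\Phi\to F$, we get $Q_{s,\bK}(F)\leq\liminf Q^n_{s,\bK}(F_n)$. Lemmas \ref{lem:LSI} and \ref{lem:criterion} then give $F\in\cD_\bB$ and
\[
\E|\nabla_\bB F|^2\leq\liminf\E_n|\nabla_\bB F_n|^2 .
\]
Apply this to $(F_n\Phi+a)e^{i\ph(g)}$ with $a\in\mathbb C$. The coefficients of $|a|^2$ converge. Since $a$ is arbitrary, the terms linear in $a$ must converge too. Thus $\E_n\partial_g(F_n\Phi)\to\E\,\partial_g(F\Phi)$, which is the claim.

4. Since $\ph(f)$ is sub-Gaussian, the entropy inequality and Lemma \ref{lem:LSI} give $\|\ph(f)F\|\lesssim|f|\,\|(1+H)^{1/2}F\|$ for cylinder functions, and by 1 on $D(H^{1/2})$. This domain is a core for $\ph(f)$. On it, the real-time fields smeared with $h(t)f(\bx)$ converge to $\ph(f)$ as $h$ tends to Dirac's $\delta$. Hence their exponentials converge strongly.
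\end{proof}

\section{Haag Duality}

\subsection{Duality and Coverings of the Cauchy Surface}

Our main result is the following.

\begin{thm}\label{thm:duality}
Assume (A) and (B). For every compact set $\bK\subset\cs$,
\[
\Ra(\bK')'=\Ra(\bK).
\]
In particular every double cone $O$, with basis $\bB$, satisfies Haag duality and the time-slice property:
\[
\Ra(O')'=\Ra(\overline O)=\Ra(\overline\bB).
\]
Moreover $\Ra(O')'=\Ra(O)$, unless the radius of $O$ belongs to a fixed countable set.
\end{thm}

It follows from a statement about coverings of $\cs$ by two sets. From now on $\{i,j\}=\{1,2\}$, and $\Aa(\bK)$ is the algebra of multiplications by bounded $\cF(\bK)$-measurable functions.

\begin{prop}\label{pro:cover}
Let $\bU_1,\bU_2$ be an open covering of $\cs$ with $\bU_1$ bounded, and let $J$ be an open time interval around $0$. There are regular sets $\bK_i\subset\bU_i$ and type I von Neumann algebras $\Na_i\subset\Ra(J\times\bU_i)$ such that $\Na_1'$ commutes with $\Na_2'$, and the center of $\Na_i$ lies in $\Aa(\bK_j)$. Consequently
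\begin{equation}\label{eq:chain}
\Ra(J\times\bU_i)'\subset\Na_i'\subset\Ra(J\times\bU_j).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
Locality and additivity give $\Ra(\bK)\subset\Ra(\bK')'$. Conversely, let $A\supset\bK$ be open. Take $J=(-\delta,\delta)$, $\bU_1=\{\operatorname{dist}(\cdot,\bK)<2\delta\}$ and $\bU_2=\cs\setminus\bK^\delta$. Then $J\times\bU_2\subset\bK'$, and $J\times\bU_1\subset A$ for small $\delta$. So $\Ra(\bK')'\subset\Ra(A)$ by (\ref{eq:chain}).

For a double cone we may assume $\bB\subset\cs$ by covariance, and then $\Ra(O')'=\Ra(\overline\bB)\subset\Ra(\overline O)\subset\Ra(O')'$.

Finally, let $O_R$ be the double cone of radius $R$ centered at $0$. The closures of the real spaces $\Ra(O_R)_{\rm sa}\Omega$ increase with $R$. As $\cH$ is separable, this family is right continuous at all but countably many $R$. At a point of right continuity the algebras $\Ra(O_R)\subset\Ra(\overline{O_R})$ have the same Tomita operator. Their common modular conjugation gives the same inclusion for the commutants, so they coincide.
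\end{proof}

We turn to the proof of Prop.~\ref{pro:cover}. By shrinking the covering and then passing to generic neighborhoods, we find regular sets $\bK_i\subset\bU_i$ whose interiors cover $\cs$. The open sets $\bB_i:=\cs\setminus\bK_j\subset\bK_i$ have positive distance, and $\bB_1$ is bounded. They are separated by the collar $\bK_0:=\bK_1\cap\bK_2$.

\subsection{The Interaction across the Collar}

\begin{lem}\label{lem:w}
There is a real function $w\in\cD_{\bB_1}\cap\cD_{\bB_2}$ such that, with $\beta_i=\nabla_{\bB_i}w$ and some $c>0$,
\begin{equation}\label{eq:w}
\E\,e^{-w}\leq1,\qquad\E\,e^{c|\beta_i|^2}<\infty,
\end{equation}
and $b(g)-\partial_gw$ is $\cF(\bK_i)$-measurable for every $g\in C_c^\infty(\bB_i)$.
\end{lem}

\begin{proof}
On the lattice, let $p$ be the density of $\ph|_\cs$ and $p_0,p_1,p_2$ those of its restrictions to $\bK_0,\bK_1,\bK_2$. Put
\[
w_n=\log\frac{p\,p_0}{p_1p_2},\qquad\beta_{i,n}=\nabla_{\bB_i}w_n=\nabla_{\bB_i}\log\frac p{p_i}.
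\]
Then $\E_ne^{-w_n}=1$. Since $p/p_i$ is the conditional density given $\ph|_{\bK_i}$,
\begin{equation}\label{eq:score}
\nabla_{\bB_i}\E_n\big[\Phi\,\big|\,\ph|_{\bK_i}\big]=\E_n\big[\nabla_{\bB_i}\Phi+\beta_{i,n}\Phi\,\big|\,\ph|_{\bK_i}\big]
\end{equation}
for cylinder functions $\Phi$. In particular $\beta_{i,n}$ has conditional mean zero. Its derivative in the remaining variables $\ph|_{\bB_j}$ has bounded Hilbert--Schmidt norm, by Lemma \ref{lem:hessian}. The Poincar\'e inequality of Lemma \ref{lem:LSI} bounds the conditional mean of $|\beta_{i,n}|^2$. As $|\beta_{i,n}|$ is Lipschitz in $\ph|_{\bB_j}$, the logarithmic Sobolev inequality and Herbst's argument \cite{BGL} give $\E_ne^{c|\beta_{i,n}|^2}\lesssim1$.

Now condition on $\ph|_{\bK_0}$. Then $e^{w_n}$ is the density of the joint law of $\ph|_{\bB_1}$ and $\ph|_{\bB_2}$ with respect to the product of its marginals. The logarithmic Sobolev inequality passes to marginals and products. So the conditional mean of $w_n$, which is a relative entropy, lies between $0$ and a constant times the conditional mean of $|\beta_{1,n}|^2+|\beta_{2,n}|^2$. The Poincar\'e inequality bounds its conditional variance in the same way. Hence $\E_nw_n^2\lesssim1$.

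Pass to a subsequence with $w_n\rightharpoonup w$. By Prop.~\ref{pro:structure}.3, $w\in\cD_{\bB_i}$ and $\partial_gw_n\rightharpoonup\partial_gw$. Convex integral functionals are lower semicontinuous under this convergence, as one sees by writing the integrand as a supremum of affine functions with cylinder coefficients. This proves (\ref{eq:w}).

Let $F=\E[\Phi|\cF(\bK_i)]$. By Prop.~\ref{pro:conv} it is the limit of the lattice conditional expectations, whose gradients in $\bB_i$ are bounded by (\ref{eq:score}). Prop.~\ref{pro:structure}.3 gives $F\in\cD_{\bB_i}$ and $\E\,\partial_gF=\E[\partial_gΦ+\Phi\,\partial_gw]$. By (\ref{eq:ibp}) this reads $\E[b(g)F]=\E[(b(g)-\partial_gw)\Phi]$. Therefore $b(g)-\partial_gw=\E[b(g)|\cF(\bK_i)]$.
\end{proof}

Put $\psi=e^{-w/2}\in\cH$, and let $e_j$ be the projection onto
\[
\cH_j=\{\Psi\in\cH:\ \Psi/\psi\text{ is }\cF(\bK_j)\text{-measurable}\}.
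\]
For $\Psi\in\cD_{\bB_i}$ put $D_i\Psi=\nabla_{\bB_i}\Psi+\frac12\beta_i\Psi$. The next lemma identifies $\cH_j$ with the kernel of $D_i$. Convergence of gradients is meant in $\cH\otimes L^2(\bB_i)$.

\begin{lem}\label{lem:kernel}
Every $\Psi\in\cH_j$ is a limit of cylinder functions $\Psi_l$ with $D_i\Psi_l\to0$. Conversely, if $\Psi_l\in\cD_{\bB_i}$, $\Psi_l\to\Psi$ and $D_i\Psi_l\to0$, then $\Psi\in\cH_j$.
\end{lem}

\begin{proof}
Let $\eta\in C_c^\infty(-1,1)$ be equal to $1$ near $0$. For the first part it suffices to take $\Psi=\psi v$, with $v$ a cylinder function of fields in the interior of $\bK_j$. Put $\Psi_k=\eta(w/k)\psi v$. Then $\Psi_k\to\Psi$ and $D_i\Psi_k=k^{-1}\eta'(w/k)\beta_i\psi v$. Distinguishing the cases $c|\beta_i|^2\leq2k$ and $c|\beta_i|^2>2k$, we get from (\ref{eq:w})
\[
\E\big[e^{-w}|\beta_i|^21_{|w|\leq k}\big]\leq\frac{2k}c+\E\big[|\beta_i|^2e^{c|\beta_i|^2/2}\big]=O(k).
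\]
So $D_i\Psi_k\to0$. For fixed $k$, replace $w$ in $\Psi_k$ by cylinder functions converging to it in $\cD_{\bB_i}$. This gives uniformly bounded cylinder functions which converge to $\Psi_k$ in the graph norm of $D_i$.

For the converse we may take the $\Psi_l$ real. The function
\[
F_{k,l}=\eta(w/k)\arctan(\Psi_l/\psi)
\]
is a smooth function of $(w,\Psi_l)$ with bounded first derivatives, so it lies in $\cD_{\bB_i}$. The chain rule gives $|\nabla_{\bB_i}F_{k,l}|\lesssim e^{k/2}|D_i\Psi_l|+k^{-1}|\beta_i|$. Apply Prop.~\ref{pro:structure}.2, and let first $l\to\infty$ and then $k\to\infty$. We obtain $\E\Var(\arctan(\Psi/\psi)|\cF(\bK_j))=0$.
\end{proof}

\subsection{The Commutant of a Local Algebra}

\begin{lem}\label{lem:projection}
The projection $e_j$ belongs to $\Ra(J\times\bU_i)$.
\end{lem}

\begin{proof}
Let $X_0\in\Ra(J\times\bU_i)'$ and $X=\int h(t)e^{itH}X_0e^{-itH}dt$, with $h$ smooth and supported close to $0$. It suffices to show that all such $X$ preserve $\cH_j$. The commutator $[H,X]$ is bounded and has the same form as $X$. Hence $X$ and $X^*$ are bounded on $D(H)$ and, by interpolation, on $D(H^{1/2})=\cD_\cs$. By Prop.~\ref{pro:structure}.4, both $X$ and $[H,X]$ commute with $\Aa(\bK_i)$.

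For cylinder functions $\Phi,\Psi$ we have
\begin{equation}\label{eq:comm}
\cE(\Phi,X\Psi)-\cE(X^*\Phi,\Psi)=\langle\Phi,[H,X]\Psi\rangle .
\end{equation}
Let $g\in C_c^\infty(\bB_i)$ be real and $U=e^{i\ph(g)}$. For all $F_1,F_2\in\cD_\cs$,
\[
\cE(UF_1,UF_2)=\cE(F_1,F_2)+\tfrac i2\big(\langle\partial_gF_1,F_2\rangle-\langle F_1,\partial_gF_2\rangle\big)+\tfrac12|g|^2\langle F_1,F_2\rangle .
\]
Replace $\Phi,\Psi$ by $U\Phi,U\Psi$ in (\ref{eq:comm}). The right hand side does not change, so
\[
\langle\partial_g\Phi,X\Psi\rangle-\langle\Phi,\partial_gX\Psi\rangle
=\langle\partial_gX^*\Phi,\Psi\rangle-\langle X^*\Phi,\partial_g\Psi\rangle .
\]
Integrate by parts with (\ref{eq:ibp}) in the first term on each side. As $\Phi$ is arbitrary, we get the identity of integrable functions
\[
\big(\partial_g+\tfrac12b(g)\big)X\Psi=X\big(\partial_g+\tfrac12b(g)\big)\Psi .
\]
By Lemma \ref{lem:w}, multiplication by $b(g)-\partial_gw$ is affiliated with $\Aa(\bK_i)$, and $\Psi$ lies in its domain. We may therefore replace $b(g)$ by $\partial_gw$ on both sides. Hence
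\[
D_iX\Psi=(X\otimes1)D_i\Psi
\]
for all cylinder functions $\Psi$, and Lemma \ref{lem:kernel} gives $X\cH_j\subset\cH_j$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{pro:cover}]
Let $\Na_i$ be the von Neumann algebra generated by $\Aa(\bK_i)$ and $e_j$. It lies in $\Ra(J\times\bU_i)$, by Prop.~\ref{pro:structure}.4 and Lemma \ref{lem:projection}. Since the interiors of $\bK_1$ and $\bK_2$ cover $\cs$, the vectors $\psi v_1v_2$ with $v_i\in\Aa(\bK_i)$ are total in $\cH$.

Let $X\in\Na_2'$ and $Y\in\Na_1'$. Then $X(\psi v_1)=\psi x$ and $Y(\psi v_2)=\psi y$, where $x$ is $\cF(\bK_1)$-measurable and $y$ is $\cF(\bK_2)$-measurable. As $X$ commutes with multiplication by $y$ and by $v_2$, and $Y$ with multiplication by $x$ and by $v_1$,
\[
XY(\psi v_1v_2)=X(y\,\psi v_1)=\psi xy=Y(x\,\psi v_2)=YX(\psi v_1v_2).
\]
So $\Na_1'$ and $\Na_2'$ commute.

On $\cH_j$, the operator $e_jv_ie_j$ is multiplication by the conditional expectation of $v_i$ given $\cF(\bK_j)$ for the measure $\psi^2\nu$. It follows that $e_j\Na_ie_j\subset\Aa(\bK_j)e_j$. Thus $e_j$ is an abelian projection of $\Na_i$. Its central support is $1$, since $\Aa(\bK_i)\cH_j$ is total, so $\Na_i$ is of type I. Finally, if $z$ is central in $\Na_i$, then $ze_j=fe_j$ with $f\in\Aa(\bK_j)$. Hence $z(\psi v_1v_2)=f\psi v_1v_2$, and $z=f$.
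\end{proof}

\section{Split Property and Relative Duality}

\subsection{The Split Property}

We write $O_1\Subset O_2$ for $\overline{O_1}\subset O_2$.

\begin{thm}\label{thm:split}
Assume (A) and (B). For double cones $O\Subset\widetilde O$ there is a type I factor $\Na$ with $\Ra(O)\subset\Na\subset\Ra(\widetilde O)$, provided their bases lie in a common plane.
\end{thm}

Prop.~\ref{pro:cover} already gives intermediate algebras of type I. The following lemma controls their centers.

\begin{lem}\label{lem:information}
Let $\bK$ and $\bL$ be disjoint regular sets, with $\bK$ compact. Then $\cF(\bK)$ and $\cF(\bL)$ have finite mutual information. In particular their joint law is absolutely continuous with respect to the product of the marginals.
\end{lem}

\begin{proof}
By lower semicontinuity it suffices to prove a uniform bound on the lattice. Choose $u_0$ so that $\bK_{u_0}$ and $\bL_{u_0}$ have positive distance. Let $Y,Y'$ be observations with profiles $m^\bK_\infty,m^\bL_\infty$ and independent noises; they determine the field in $\bK$ and in $\bL$. Since $I(Y;Y')=I(\ph;Y)-I(\ph;Y|Y')$, formulas (\ref{eq:inf}) and (\ref{eq:var}) give
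\[
I(Y;Y')=\frac12\int_0^\infty\!\!\int_0^\infty\E_n\big\|1_{\bK_u}\Gamma1_{\bL_v}\big\|^2_{\rm HS}\,du\,dv,
\]
where $\Gamma$ is the covariance of a random tilt with profile $m_u^\bK+m_v^\bL$.

The Hilbert--Schmidt norm is always $\lesssim1$, because $\Gamma\leq S$. For $u\geq\max(v,2u_0)$, Lemma \ref{lem:graded} and Prop.~\ref{pro:plane}(c) bound it by a constant times
\[
u^{-2}+\|T_u\|_2\,\|\Gamma1_{\bL_v}\|\lesssim u^{-5/8}(1+v)^{-3/4}.
\]
For $v\geq\max(u,2u_0)$ the transposed inequality for $\bL$ bounds it by a constant times
\[
v^{-2}+\|T_v\|_2\sup_{\bx\in\bK_u}\int_\cs\Gamma(\bx,\by)\,d\by\lesssim v^{-5/8}(1+u)^{-3/4}.
\]
In both cases we used that $\bK_{u_0}$ is bounded. These bounds are square integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Choose $O\Subset O_1\Subset O_2\Subset\widetilde O$, all based on $\cs$. Apply (\ref{eq:chain}) to two coverings, with disjoint collars lying between the bases of $O_1$ and $O_2$, and with a short interval $J$. We get commuting type I algebras $\mathfrak M_1\supset\Ra(O_1)$ and $\mathfrak M_2\supset\Ra(O_2')$. Their centers $\mathfrak Z_1,\mathfrak Z_2$ lie in $\Aa(\bK)$ and $\Aa(\bL)$, with $\bK,\bL$ as in Lemma \ref{lem:information}. By that lemma the map $\Theta:a_1\otimes a_2\mapsto a_1a_2$ is normal on $\mathfrak Z_1\,\overline\otimes\,\mathfrak Z_2$.

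Let $p_i\in\mathfrak M_i$ be abelian projections with central support $1$. Then $p_iap_i=\phi_i(a)p_i$ for normal completely positive maps $\phi_i:\mathfrak M_i\to\mathfrak Z_i$. Between vectors of the total set $\mathfrak M_1\mathfrak M_2\,p_1p_2\cH$, the matrix elements of $\Theta$ factor through $\phi_1\otimes\phi_2$, so they are normal. Hence $\Theta$ extends to a normal homomorphism on $\mathfrak M_1\,\overline\otimes\,\mathfrak M_2$.

The rest is a known argument, cf.\ \cite{Buc,DDFL}. Let $z\neq0$ be the central support of $\Theta$ in $\Ra(O_1)\,\overline\otimes\,\Ra(O_2')$. Let $P$ be a projection in $\Ra(O)\,\overline\otimes\,\Ra(\widetilde O')$ with $\Theta(P)=0$. Then $Pz=0$, and the time translates $P(t)$ commute with $z$ for small $t$. By positivity of the energy this implies $P(t)z=0$ for all $t$ \cite{Bor}. Averaging over $t$ in the state $\Omega\otimes\Omega$, which is the unique invariant vector and is separating, we find $P=0$.

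So $\Theta$ is an isomorphism of $\Ra(O)\,\overline\otimes\,\Ra(\widetilde O')$ onto $\Ra(O)\vee\Ra(\widetilde O')$. Both algebras have cyclic and separating vectors, so $\Theta$ is implemented by a unitary $U$. Take $\Na=U(\mathcal B(\cH)\otimes1)U^*$.
\end{proof}

\subsection{Relative Duality in $V_+$}

As in \cite{Cam}, we put $O^c=O'\cap V_+$, and $\mathfrak M^c=\mathfrak M'\cap\Ra(V_+)$ for an algebra $\mathfrak M$.

\begin{thm}\label{thm:relative}
Assume (A) and (B). For every double cone $O$ with $\overline O\subset V_+$,
\[
\Ra(O^c)^c=\Ra(\overline O),\qquad\Ra(\overline O)^c=\Ra(O^c).
\]
\end{thm}

\begin{proof}
Because of the mass gap, the algebra of every forward light cone is $\mathcal B(\cH)$ \cite{SW}. By Theorem \ref{thm:duality} it is thus enough to show that $\Ra(O')\subset\Ra(O^c)$. After a Lorentz transformation the basis of $O$ lies in a plane $t=t_0$. Choose concentric double cones $O\Subset O_1\Subset O_2\Subset O_3\Subset V_+$ based on this plane.

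We claim that $\mathfrak M:=\Ra(O_3)\vee\Ra(O_2^c)$ equals $\mathcal B(\cH)$. For $t\geq t_0$, the points of $V_+\setminus O_2^c$ at time $t$ form a closed disc $\mathbf D_t$. Its distance $a>0$ from the boundary of the section of $V_+$ does not depend on $t$. By additivity, $\mathfrak M$ contains $\Ra(V_+\cap\{t_0<t<T\})$ for some $T>t_0$. Given such a $T$, take $t$ slightly smaller than $T$. By the time-slice property, $\mathfrak M$ contains the algebra of the double cone based on the $a/2$-neighborhood of $\mathbf D_t$. This double cone contains $\mathbf D_{t'}$ for $t\leq t'<t+a/4$, so by additivity we can replace $T$ by $T+a/8$. Hence $\mathfrak M$ contains the algebra of a translate of $V_+$, which proves the claim.

Let $\Na$ be a type I factor with $\Ra(O_1)\subset\Na\subset\Ra(O_2)$. Then $\Ra(O_3)=\Na\vee(\Na'\cap\Ra(O_3))$, and the claim gives
\[
\Na'=\big(\Na'\cap\Ra(O_3)\big)\vee\Ra(O_2^c).
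\]
Let $\bK$ be the closed annulus between the bases of $O_1$ and $O_3$, so that $\bK'=O_1\cup O_3'$. By Theorem \ref{thm:duality},
\[
\Na'\cap\Ra(O_3)\subset\Ra(\bK')'=\Ra(\bK)\subset\Ra(O^c).
\]
Therefore $\Ra(O_2')\subset\Na'\subset\Ra(O^c)$. Let $O_2$ decrease to $O$.
\end{proof}

\subsection{Superselection Sectors}

Duality for disconnected regions and the split property exclude localized charges, by the mechanism familiar from the locally Fock case \cite{Dri}.

\begin{thm}\label{thm:DHR}
Assume (A) and (B). Every localized transportable endomorphism of the net $O\mapsto\Ra(\overline O)$ is equivalent to a multiple of the vacuum representation.
\end{thm}

\begin{proof}
Let $\rho$ be localized in $O$, and choose $O\Subset O_1\Subset O_2$, all based on $\cs$. Let $U$ be a unitary which transports $\rho$ to a distant double cone based on $\cs$, and let $\widehat O$ be a slight enlargement of the latter. Theorem \ref{thm:duality}, applied to the union of the two closed bases, gives $U\in\Ra(O_1)\vee\Ra(\widehat O)$.

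Choose a type I factor with $\Ra(\overline{O_2})\subset\Na\subset\Ra(\widehat O)'$. Let $T\in\Ra(O_1)$ be the slice of $U\in\Na\,\overline\otimes\,\Na'$ by a normal functional on $\Na'$. For $A\in\Ra(O_2)$ we have $U\rho(A)=AU$, and $\rho(A)\in\Na$ by duality; hence $T\rho(A)=AT$. The same relation holds for $A$ localized in $O_1'$. By additivity, the time-slice property and local normality of $\rho$, it holds for all local $A$. The slices $T$ have no common null vector, so $\rho$ is a multiple of the irreducible vacuum representation.
\end{proof}

\appendix

\section{A Mass on the Cauchy Surface}\label{app:plane}

We prove Prop.~\ref{pro:plane} by comparing $S_s$ with the Green function of a linear operator. The inequalities on $\eps\Z^3$ are first derived in boxes and then pass to the monotone limit. Put $|\tau|_\eps=\max(|\tau|,\eps)$.

\begin{lem}\label{lem:potential}
There is a constant $c$ such that, for $x=(\tau,\bx)$,
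\[
3\lambda\big(S(0)-S_s(x,x)\big)\leq c+V_s(\tau),\qquad
V_s(\tau):=c\,1_{|\tau|\leq1}\min\big(|\tau|_\eps^{-1},\,s|\tau|_\eps^{-1/2}\big).
\]
\end{lem}

\begin{proof}
Condition on the field at the fixed points of $\theta$. Then $\ph_x$ and $\ph_{\theta x}$ are independent and equally distributed, so $S(x,x)-S(x,\theta x)$ is the mean conditional variance of $\ph_x$. By (\ref{eq:DSS}) it is at most $S_s(x,x)$. Hence
\[
S(0)-S_s(x,x)\leq S(x,\theta x)\lesssim1+|\tau|_\eps^{-1}.
\]
On the other hand, $u_4\leq0$ and (\ref{eq:basic}) give $-\partial_sS_s(x,x)\leq\int_\cs S(x,\by)^2d\by\lesssim1+|\tau|_\eps^{-1/2}$.
\end{proof}

Note that $\int V_s\,d\tau\lesssim\log(2+s)$. Integration by parts gives the Schwinger--Dyson equation
\[
\big(-\Delta+r+a_\eps+s\delta_\cs+3\lambda S_s(x,x)\big)S_s(x,y)+\lambda u_4(x,x,x,y)=\delta(x-y).
\]
By (\ref{eq:tree}) and $S_s\leq S$, the term $\lambda u_4$ is at least $-6\lambda^2\int S(x-z)^3S_s(z,y)\,dz$. Let $\ell$ be the convolution operator with symbol
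\[
\ell(k)=6\lambda^2\int S(x)^3(1-\cos k\cdot x)\,dx,\qquad0\leq\ell(k)\lesssim1+|k|.
\]
The counterterms cancel: $a_\eps+3\lambda S(0)-6\lambda^2\int S^3$ is bounded by (\ref{eq:basic}). With Lemma \ref{lem:potential} we obtain, for any constant $M>0$ and a suitable constant $M'$,
\begin{equation}\label{eq:subsolution}
\mathcal L_sS_s\leq\delta+M'S_s,\qquad\mathcal L_s:=-\Delta+\ell+M-V_s+s\delta_\cs .
\end{equation}

After Fourier transform in $\bx$, the form of $\mathcal L_s$ at momentum $\bp$ is $q_\bp(u)+s|u(0)|^2$, where $u$ is a function of $\tau$ and
\[
q_0(u)=\|u'\|^2+\langle u,\ell u\rangle+\int(M-V_s)|u|^2d\tau .
\]
Since the off-diagonal entries of $\mathcal L_s$ are non-positive,
\begin{equation}\label{eq:qp}
q_\bp(u)\geq q_0(|u|)+c|\bp|^2\|u\|^2
\end{equation}
for some $c>0$. If $v(0)=0$, Hardy's inequality gives $\|V_sv\|\lesssim\|v'\|$. We can therefore fix $M$, independently of $s$, so that
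\begin{equation}\label{eq:coercive}
q_0(v)\geq\tfrac12\|v\|_{H^1}^2\qquad\text{whenever }v(0)=0 .
\end{equation}

Let $\omega_s(\bp)$ be the minimum of $q_\bp(u)$ under the constraint $u(0)=1$, and let $u_s$ be the minimizer for $\bp=0$. Fix a smooth function $\zeta$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $v(0)=0$ we have $|q_0(\zeta,v)|\lesssim\|v\|_{H^1}$, again by Hardy's inequality. Writing $u_s=\zeta+v$ and using (\ref{eq:coercive}), we find
\begin{equation}\label{eq:minimizer}
\|u_s\|_{H^1}\lesssim1,\qquad\omega_s(0)\geq q_0(\zeta)-O(1)\geq-O(\log(2+s)).
\end{equation}

\begin{proof}[Proof of Prop.~\ref{pro:plane}]
For bounded $s$, (a) and the first part of (c) follow from $S_s\leq S$. So let $s$ be so large that $s+\omega_s(0)\geq s/2$. Decomposing $u=u(0)u_s+v$ and using (\ref{eq:qp}) and (\ref{eq:coercive}), we see that $\mathcal L_s$ is strictly positive. Its off-diagonal entries are non-positive, so $G_s:=\mathcal L_s^{-1}$ has a non-negative kernel. By the definition of $\omega_s$ and $u_s$,
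\begin{equation}\label{eq:green}
\widehat G_s(\bp)=\frac1{s+\omega_s(\bp)}\ \text{ on }\cs\times\cs,\qquad
\int_\cs G_s((\tau,\bx),\by)\,d\by=\frac{u_s(\tau)}{s+\omega_s(0)} .
\end{equation}
Inequality (\ref{eq:subsolution}) gives $S_s\leq G_s+M'G_sS_s$, where products are now taken over the whole lattice. Using the transposed inequality and $S_s\leq S$, we get
\begin{equation}\label{eq:comparison}
S_s\leq G_s+M'SG_s,\qquad S_s\leq G_s+G_s',\qquad G_s':=G_s(M'+M'^2S)G_s .
\end{equation}

(a) This follows from the first inequality in (\ref{eq:comparison}), with (\ref{eq:minimizer}) and (\ref{eq:green}).

(b) The bound on $\|G_s\|_1=\widehat G_s(0)$ follows from (\ref{eq:minimizer}). On $\cs\times\cs$ we have $\|G_s'\|_1\lesssim s^{-2}\|u_s\|^2\lesssim s^{-2}$. By (\ref{eq:qp}) and the one-dimensional Sobolev inequality, $q_\bp(u)\geq(c|\bp|-\int V_s)\|u\|_\infty^2$ for some $c>0$. So $\omega_s(\bp)\to\infty$ as $|\bp|\to\infty$, uniformly in $\eps$.

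(c) Since $\int S^3|x|^2\lesssim1$, we have $|\ell(k_0,\bp)-\ell(k_0,0)|\lesssim|\bp|^2$. Testing $q_\bp$ with $u_s$ gives $0\leq\omega_s(\bp)-\omega_s(0)\lesssim|\bp|^2$, and so
\[
\int_\cs(1-\cos\bp\cdot\by)\,G_s(0,\by)\,d\by\lesssim s^{-2}|\bp|^2 .
\]
Letting $\bp\to0$ we get $\int_\cs|\by|^2G_s(0,\by)\,d\by\lesssim s^{-2}$. With the bound on $G_s'$ this is the first part of (c). The mass on $\cs$ is invariant under the spatial reflections of the lattice, so $S_s(0,\by)\leq S_s(0,\bx)$ for $|\bx|_1\leq|\by|_\infty$ \cite{MMS}. Averaging over $\frac12|\by|_\infty\leq|\bx|_1\leq|\by|_\infty$ gives the second part.

(d) For $s=\infty$, (\ref{eq:subsolution}) holds off $\cs$. So (\ref{eq:comparison}) holds with the Green function $G_\infty$ of the restriction of the form to functions vanishing on $\cs$. Let $v(\sigma)$ be the integral of $G_\infty((\sigma,0),\cdot)$ over the plane at time $\tau$. Then $q_0(v,f)=f(\tau)$ for all $f$ with $f(0)=0$. The function $v_0(\sigma)=\min(\sigma_+,\tau)\zeta(\sigma)$ has $\|v_0\|\lesssim\tau$. By Hardy's inequality and $\ell(k)\lesssim1+|k|$, it satisfies
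\[
|q_0(v_0,f)-f(\tau)|\lesssim\tau\|f\|_{H^1}.
\]
Now (\ref{eq:coercive}) gives $\|v-v_0\|_{H^1}\lesssim\tau$. Hence $v(\tau)=\tau+O(\tau^{3/2})$, and the contribution of $G'_\infty$ is $\lesssim\|v\|^2\lesssim\tau^2$.
\end{proof}

\section{Boundary Conditions}\label{app:box}

\begin{proof}[Proof of Lemma \ref{lem:box}]
The box measure is obtained from the torus measure by raising a mass $s$ from $0$ to $\infty$, successively on the three coordinate planes at distance $L/2$ from the origin. Let $\Pi$ be one of them, and $S^\circ$ the two-point function during this process. Let $h\geq0$ be in $C_c^\infty(\R^3)$. Two applications of (\ref{eq:gauss}) give
\[
\langle\ph_z^2e^{\ph(h)}\rangle\leq\big(S^\circ(z,z)+(S^\circ h)(z)^2\big)\langle e^{\ph(h)}\rangle .
\]
With Griffiths' inequality and $u_4\leq0$ we obtain
\[
0\leq-\partial_s\log\langle e^{\ph(h)}\rangle\leq\frac12\int_\Pi(S^\circ h)^2,\qquad
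0\leq-\partial_s(S^\circ h)(x)\leq\int_\Pi S^\circ(x,z)(S^\circ h)(z)\,dz .
\]
By Prop.~\ref{pro:plane}(a) on the torus, $\int_\Pi S^\circ(x,z)\,dz\lesssim(1+s)^{-1}$. By reflection positivity, the integrals of $S$ over parallel planes decrease with the distance up to $L/2$. So by (A) they are $\lesssim L^{-1}$ at distances of at least $L/4$. Hence $\sup_\Pi S^\circ h\lesssim\min(s^{-1},L^{-1})$ for large $L$.

Both right hand sides above are thus $\lesssim(1+s)^{-1}\min(s^{-1},L^{-1})$, whose integral over $s$ tends to $0$ as $L\to\infty$, uniformly in $\eps$. It follows that the box and torus measures have the same limiting Laplace transforms at all $h\geq0$, so the smeared fields under $\mu_n$ converge in law to those under $\mu$. It also follows that the difference of the expectations of $\ph_x\ph(h)$ tends to $0$, uniformly in $x$.

Finally let $f\geq0$, and let $\ph(h)$ be an average of $\ph_\sigma(f)$ over $|\sigma-\tau|<\delta$. The variance of $\ph_\tau(f)$ is smaller in the box than on the torus. Therefore $\limsup_n\E_n(\ph_\tau(f)-\ph(h))^2$ is bounded by the same quantity for the tori, which is $\lesssim\delta|f|^2$ by the infrared bound. Let $\delta\to0$; the case of general $f$ follows by linearity.
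\end{proof}

\end{document}
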